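\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem*{Main}{Main Theorem}
\newtheorem*{Cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\one}{{1\hskip-2.5pt{\rm l}}}
\newcommand{\Ham}{\mathit{Ham}}
\newcommand{\Symp}{\mathit{Symp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Growth and distortion of symplectomorphisms]
{Growth and distortion of symplectomorphisms\\
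on symplectically non-positive manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider closed symplectic manifolds whose first Chern class is a non-positive multiple of the symplectic class, such as Calabi--Yau manifolds and projective hypersurfaces of general type. We show that every non-trivial element of a finitely generated group of Hamiltonian diffeomorphisms of such a manifold is undistorted. Hence, in every dimension, a non-uniform higher rank lattice has finite image in the identity component of the symplectomorphism group. If the multiple is negative, we also prove a universal polynomial lower bound for the growth of the differential under iteration. The manifolds may be simply connected.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,\om)$ be a closed connected symplectic manifold of dimension $2d$ with a Riemannian metric, and let $\varphi$ be a smooth symplectomorphism. We measure the iterates of $\varphi$ in two ways. The first is the {\em growth sequence}, together with its running maximum,
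\[
\Gamma_n(\varphi):=\max\Big(\max_M|d\varphi^n|,\ \max_M|d\varphi^{-n}|\Big),
\qquad
\overline\Gamma_n(\varphi):=\max_{k\le n}\Gamma_k(\varphi).
\]
The second is the word length $\|\varphi^n\|$ in a finitely generated group containing $\varphi$. The notation $a_n\lesssim b_n$ means that $a_n\le C(b_n+1)$ with $C$ independent of $n$. The element $\varphi$ is {\em undistorted} if $\|\varphi^n\|\gtrsim n$.

Polterovich \cite{Pol} found that for $\varphi\in\Ham(M,\om)\setminus\{\one\}$ both sequences have lower bounds whose type depends only on $M$, provided that $\pi_2(M)=0$. The bound is $\sqrt n$ on standard tori. It is $n$ on {\em symplectically hyperbolic} manifolds, where the lift of $\om$ to the universal cover $\wt M$ has a bounded primitive. For these manifolds Bae \cite{Bae} extended the bound on $\Gamma_n$ to the identity component $\Symp_0(M,\om)$, and Gal and K\k{e}dra \cite{GK} gave a second proof of the bound on the word length. See \cite{FH} for surfaces and \cite{FS} for exact manifolds.

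In higher dimensions these results rest on the action difference of two fixed points, which is a real number only if $\om$ vanishes on $\pi_2(M)$. This excludes all closed simply connected manifolds. Some of those are known to have no Hamiltonian torsion: Atallah and Shelukhin \cite{AS} proved this for Calabi--Yau and negatively monotone manifolds, and Bai, Shelukhin, Wilkins and Xu \cite{BSWX} for manifolds which are not uniruled. As far as we know, however, no rate for either sequence, valid for all $\varphi\in\Ham(M,\om)\setminus\{\one\}$, has been established on any closed simply connected manifold.

We impose the hyperbolicity condition on a different cohomology class. Call $(M,\om)$ {\em symplectically non-positive} if, for some $\kappa\ge0$, a closed $2$-form representing
\[
c_1(M)+\kappa[\om]\in H^2(M,\R)
\]
has a bounded primitive on $\wt M$. Call it {\em symplectically negative} if this holds with some $\kappa>0$. Symplectic hyperbolicity is the formal limit $\kappa=\infty$.

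The basic case is $c_1(M)=-\kappa[\om]$. It includes tori, nilmanifolds and solvmanifolds with invariant symplectic forms, K\"ahler $K3$ surfaces, and all K\"ahler--Einstein manifolds of non-positive scalar curvature. A smooth hypersurface of degree $m$ in $\C P^{d+1}$ is non-positive for $m\ge d+2$ and negative for $m\ge d+3$. A simply connected manifold is non-positive exactly when there is no sphere on which both $\om$ and $c_1$ are positive.

\begin{Main}
Let $(M,\om)$ be a closed connected symplectic manifold.
\begin{enumerate}
\item If $M$ is symplectically non-positive, then $\|\varphi^n\|\gtrsim n$ for every element $\varphi\ne\one$ of every finitely generated subgroup of $\Ham(M,\om)$.
\item If $M$ is symplectically negative, then every $\varphi\in\Symp_0(M,\om)\setminus\{\one\}$ satisfies
\[
\overline\Gamma_n(\varphi)\gtrsim n^{1/3}(\log 2n)^{-2/3}.
\]
\end{enumerate}
\end{Main}

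The rate in (1) is optimal, and on tori it improves the bound $\sqrt n$ of \cite{Pol}. Finite order rotations of $S^2$ show that both statements fail for $\kappa<0$. We do not know whether (2) holds with a linear rate, with $\Gamma_n$ in place of $\overline\Gamma_n$, or for Hamiltonian diffeomorphisms when $\kappa=0$.

Part (1) has the following consequence for the Zimmer program.

\begin{Cor*}
Let $G$ be an irreducible non-uniform lattice in a connected semisimple Lie group which has finite center, no compact factors and real rank at least two. If $(M,\om)$ is symplectically non-positive, then any homomorphism $G\to\Symp_0(M,\om)$ factors through a finite group.
\end{Cor*}

In contrast with the theorem of Brown, Fisher and Hurtado \cite{BFH} on smooth actions, there is no restriction on $\dim M$. For a lattice with non-central torsion, such as $SL(3,\Z)$ itself, one can use the absence of Hamiltonian torsion instead. That argument gives nothing for torsion-free lattices, such as most congruence subgroups.

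Our substitute for the action is the {\em augmented index}, which is the mean index plus $2\kappa$ times the action. This combination goes back to \cite{Pol2}, and Ginzburg and G\"urel \cite{GG} used it with spectral invariants to prove the Conley conjecture for negatively monotone manifolds. Up to a bounded error we extend it to a function on $\wt M$, by combining the cocycle of \cite{GK} with the determinant cocycle behind the quasimorphisms of \cite{BG,En,Sh}. We then prove a dichotomy: either two periodic points have different augmented indices, or the spectral norm of $\varphi^n$ is exactly $n$ times that of $\varphi$. For (2) we need a second tool. It is a bound for the rotation of the differential of a bi-Lipschitz symplectic map, in the spirit of John's rotation problem \cite{Jo,AIPS}, and we prove it by Floer theory.

\section{Preliminaries}

\subsection{Cofilling function}

A closed $2$-form $\sigma$ on $M$ has an exact lift $\wt\sigma$ to $\wt M$ if and only if it vanishes on $\pi_2(M)$.

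\begin{Def}[see \cite{Pol,Bae}]
For such a form, the {\em cofilling function} is
\[
u_\sigma(s):=\inf_{d\theta=\wt\sigma}\ \sup_{B(s)}|\theta|,
\]
where $B(s)\subset\wt M$ is the ball of radius $s$ about a base point.
\end{Def}

Adding an exact form to $\sigma$ changes $u_\sigma$ by a bounded amount, and does not affect the existence of a bounded primitive.

\subsection{Rotation and indices}

Let $A$ be a linear symplectic map between Hermitian spaces of complex dimension $d$. Write $A=A'+A''$ with $A'$ complex linear and $A''$ antilinear. The identity $\om(Av,AJv)=|v|^2$ reads $|A'v|^2-|A''v|^2=|v|^2$. Applied to $A$ and to its transpose, it shows that $A'$ is invertible and that
\begin{equation}\label{eqn:norms}
\|(A')^{-1}\|\le1,\qquad \|A''(A')^{-1}\|<1,\qquad\|(A')^{-1}A''\|<1.
\end{equation}
Put $\delta(A):=\det_\C A'/|\det_\C A'|$. This is a unitary map between the determinant lines. We have $(AB)'=A'(1+Z)B'$ with $Z=(A')^{-1}A''B''(B')^{-1}$, and $\|Z\|<1$. Hence
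\begin{equation}\label{eqn:defect}
\delta(AB)=e^{-i\pi b(A,B)}\delta(A)\delta(B),\qquad |b(A,B)|\le d/2,
\end{equation}
where $b=-\frac1\pi\operatorname{Im}\operatorname{tr}\log(1+Z)$ is continuous and vanishes if $A$ or $B$ is unitary.

For a path $A_t$ in $Sp(2d)$, its {\em rotation} $\rho$ is $-1/\pi$ times the total change of $\arg\delta(A_t)$. By \eqref{eqn:defect}, rotation is additive up to an error $d$ under pointwise products of paths. If $\dot A_t=S_tA_t$, then $\dot A'(A')^{-1}=S'+S''A''(A')^{-1}$ has norm at most $2\|S\|$, so
\begin{equation}\label{eqn:hess}
|\rho|\le d\int\|S_t\|\,dt.
\end{equation}
For a path starting at the identity, the {\em mean index} $\Delta$ is the homogenization of $\rho$ under iteration. It is homogeneous and continuous, and
\begin{equation}\label{eqn:indices}
|\Delta-\rho|\le d/2,\qquad|\Delta-\mu|\le d,
\end{equation}
where $\mu$ is the Conley--Zehnder index of a non-degenerate path; see \cite{SZ,BG}.

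For $H\colon S^1\times M\to\R$ we define $X_H$ by $\iota_{X_H}\om=-dH$. We write $\varphi_H^t$ for its flow and $\varphi_H=\varphi_H^1$. An {\em orbit} of $H$ will always mean a contractible $1$-periodic orbit. An orbit $x$ with a capping disc $D$ is denoted by $\bar x$, and has the action
\[
\A(\bar x)=\int_0^1H_t(x(t))\,dt-\int_D\om.
\]
The numbers $\rho(\bar x)$, $\Delta(\bar x)$, $\mu(\bar x)$ are those of the linearized flow in a unitary trivialization over $D$. With these signs, a non-degenerate maximum of a $C^2$-small function has $\mu=d$. Attaching a sphere $S$ to $D$ changes $\A$ by $-\om(S)$ and $\Delta$ by $-2c_1(S)$. Two cappings are identified if both changes are zero.

We put $H^{(k)}_t=kH_{kt}$ and $\overline H_t=-H_{-t}$. These Hamiltonians generate $\varphi_H^k$ and $\varphi_H^{-1}$. The orbits of $\overline H$ are the reversed orbits of $H$, and they have the opposite action and mean index.

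\subsection{Spectral invariants}

We use Floer homology with rational Novikov coefficients, graded by $\mu$. The fundamental class $[M]$ has degree $d$. For non-degenerate $H$, let $c(H)$ be the infimum, over the Floer cycles representing $[M]$, of the largest action occurring in the cycle. This function extends to all $H$ and has the following properties on every closed symplectic manifold \cite{Sch,Oh,Us,FOOO}.
\begin{itemize}
\item[(S1)] $c(0)=0$ and $|c(H)-c(K)|\le\int_0^1\max|H_t-K_t|\,dt$. The number $c(H)$ depends only on the mean value of $H$ and on the homotopy class of the path $\varphi_H^t$ with fixed ends.
\item[(S2)] $c(H\#K)\le c(H)+c(K)$, where $H\#K$ generates $\varphi_H^t\varphi_K^t$.
\item[(S3)] If $H$ is non-degenerate, then $c(H)=\A(\bar x)$ for a capped orbit with $\mu(\bar x)=d$.
\item[(S4)] $\gamma(H):=c(H)+c(\overline H)$ is positive if $\varphi_H\neq\one$.
\end{itemize}

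If $c_1$ vanishes on $\pi_2(M)$, then Floer homology and its product are defined by ordinary transversality \cite{HS,PSS}. In this case we have one more property.
\begin{itemize}
\item[(S5)] If $c_1|_{\pi_2(M)}=0$, then $\gamma(H)$ depends only on $\varphi_H$. We then write it as $\gamma(\varphi_H)$.
\end{itemize}
Indeed, by \cite{Se1} a Hamiltonian loop generated by $G$ identifies the Floer complexes of $H$ and $G\#H$, up to shifts of action and degree which do not depend on $H$. The identification is Novikov linear and commutes with continuation maps. The Novikov field lies in degree zero, so the top degree homology is the line spanned by $[M]$. Thus $[M]$ is multiplied by a non-zero scalar independent of $H$, and $c(G\#H)-c(H)$ is independent of $H$. Taking $H=0$ and $H=\overline G$ shows that this constant equals both $c(G)$ and $-c(\overline G)$. The same applies to $\overline G$. As loops are central in the universal cover of $\Ham(M,\om)$, we obtain $\gamma(G\#H)=\gamma(H)$.

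\section{The augmented index}\label{sec:aug}

From now on we fix $\kappa\ge0$ such that $c_1+\kappa[\om]$ vanishes on $\pi_2(M)$.

\begin{Def}
The {\em augmented index} of an orbit $x$ of $H$ is
\[
I_H(x):=\Delta(\bar x)+2\kappa\A(\bar x).
\]
It does not depend on the capping.
\end{Def}

\subsection{A function on the universal cover}

Fix a compatible almost complex structure and a Hermitian connection $\nabla$ on $TM$. Let $\cL=\det_\C TM$, and write its curvature as $-2\pi i\eta$, so that $[\eta]=c_1$. Put
\[
\sigma:=\eta+\kappa\om,
\]
and let $\theta$ be a primitive of $\wt\sigma$. We use the same letter for a form on $M$ and for its lift when no confusion can arise.

For a symplectomorphism $\psi$, the map $\delta(d\psi)$ is a unit section of $\operatorname{Hom}(\cL,\psi^*\cL)$. It defines a real $1$-form $\tau_\psi$ on $M$ by
\[
\nabla\delta(d\psi)=-i\pi\,\tau_\psi\otimes\delta(d\psi).
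\]
Now let $\{\psi_t\}_{t\in[0,1]}$ be a symplectic isotopy from $\one$ to $\psi$, with vector field $X_t$ and lift $\wt\psi_t$ starting at the identity. Choose functions $H_t$ on $\wt M$ with $dH_t=-\iota_{X_t}\om$. For a Hamiltonian isotopy we take the lift of its Hamiltonian. The section $\delta(d\psi_t)$ over $M\times[0,1]$ defines a $1$-form $\tau$ there by the formula above. Let $R(x)$ be the integral of $\tau$ over $\{x\}\times[0,1]$. For $\tilde x\in\wt M$ over $x$, set
\begin{equation}\label{eqn:F}
F(\tilde x):=R(x)+2\kappa\int_0^1H_t(\wt\psi_t\tilde x)\,dt-2\int_0^1\theta(X_t)(\wt\psi_t\tilde x)\,dt.
\end{equation}

\begin{Lemma}\label{lem:F}
The function $F$ has the following properties.
\begin{enumerate}
\item $dF=\tau_\psi-2(\wt\psi_1^*\theta-\theta)$. In particular, for fixed $\theta$, the map $\wt\psi_1$ determines $F$ up to a constant.
\item Let $x$ be an orbit of a Hamiltonian $H$, let $\tilde x$ be a lift of $x(0)$, and let $F_n$ be the function associated with $H^{(n)}$. Then $|F_n(\tilde x)-nI_H(x)|\le d/2$, for every choice of $\theta$.
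\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\Psi(x,t)=\psi_t(x)$. The curvature of the line bundle containing $\delta(d\psi_t)$ is $-2\pi i(\Psi^*\eta-\eta)$, so $d\tau=2(\Psi^*\eta-\eta)$. Since $\tau_\one=0$, Cartan's formula gives
\[
\tau_\psi=dR+2\int_0^1\psi_t^*(\iota_{X_t}\eta)\,dt.
\]
On $\wt M$ we have $\iota_{X_t}\eta=\iota_{X_t}d\theta+\kappa\,dH_t$, and
\[
\int_0^1\wt\psi_t^*(\iota_{X_t}d\theta)\,dt=\wt\psi_1^*\theta-\theta-d\int_0^1\theta(X_t)\circ\wt\psi_t\,dt.
\]
Together these prove (1).

Let $D$ be a capping of $x$. A unitary trivialization over $D$ gives a unit section of $\cL$ whose connection form has integral $-2\pi i\int_D\eta$ along $x$. Hence $R(x(0))=\rho(\bar x)+2\int_D\eta$. By Stokes' theorem the last integral in \eqref{eqn:F} equals $\int_D\sigma$. It follows that
\[
F_1(\tilde x)=\rho(\bar x)+2\kappa\A(\bar x).
\]
We apply this to $H^{(n)}$ and the $n$-fold iterate of $\bar x$. Then (2) follows from \eqref{eqn:indices} and the homogeneity of $\Delta$ and $\A$.
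\end{proof}

\subsection{Orbits with different augmented indices}

\begin{Lemma}\label{lem:carrier}
Every Hamiltonian $H$ has an orbit $x$ with
\[
2\kappa\,c(H)\le I_H(x)\le2\kappa\,c(H)+2d.
\]
\end{Lemma}

\begin{proof}
If $H$ is non-degenerate, take the orbit from (S3). It satisfies $0\le\Delta(\bar x)\le2d$ by \eqref{eqn:indices}. In general, take non-degenerate $H_j$ converging smoothly to $H$, with such orbits $x_j$. A subsequence of $x_j$ converges to an orbit $x$ of $H$. The augmented index is independent of the capping, so we may compute it with convergent cappings. Thus $I_{H_j}(x_j)\to I_H(x)$, while $c(H_j)\to c(H)$ by (S1).
\end{proof}

In particular, a Hamiltonian loop has a contractible trajectory, so all its trajectories are contractible. Hence the lift $\wt\psi_1$ of a Hamiltonian diffeomorphism does not depend on the Hamiltonian isotopy.

The next lemma is the key to the case $\kappa=0$. It can be seen as a version, for non-isolated orbits, of the persistence of symplectically degenerate maxima under iteration \cite{Gi}. The regularity of constant pairs of pants used in its proof is due to Seidel \cite{Se2}; see also \cite[Section 3]{CGG1}.

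\begin{Lemma}\label{lem:double}
Suppose that $c_1|_{\pi_2(M)}=0$ and that every orbit of $H^{(2)}$ has $\Delta<1$. Then $c(H^{(2)})=2c(H)$.
\end{Lemma}

\begin{proof}
By (S2) we only need $c(H^{(2)})\ge2c(H)$. The mean index is continuous and independent of the capping, so by compactness the hypothesis is open in $H$. By (S1) we may therefore assume that $H$ and $H^{(2)}$ are non-degenerate. We may also assume that distinct capped orbits of $H$ have distinct actions. Indeed, $\om(\pi_2(M))$ is countable, and we can add to $H$ a small function which is constant near the graph of each orbit in $S^1\times M$.

By \eqref{eqn:indices}, every orbit of $H^{(2)}$ has $\mu\le d$. There are thus no boundaries in degree $d$, and $[M]$ is represented by a {\em unique} Floer cycle of $H^{(2)}$. Let $\xi$ be a Floer cycle of $H$ representing $[M]$, and let $a\bar x$, $a\neq0$, be its term of largest action. Then $\mu(\bar x)=d$ and $\A(\bar x)\ge c(H)$. Since $[M]$ is the unit, the unique cycle above is the pair-of-pants product $\xi*\xi$. It suffices to show that the iterate $\bar x^2$, whose action is $2\A(\bar x)$, occurs in $\xi*\xi$.

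Realize the pair of pants $S$ as a double cover of $\R\times S^1$ with one branch point, and pull back the coordinate $t\in S^1$. The product counts solutions $u\colon S\to M$ of
\[
(du-X_{H_t}\otimes dt)^{0,1}=0
\]
for a domain dependent almost complex structure. A solution from $(\bar x_1,\bar x_2)$ to $\bar y$ has energy $\A(\bar x_1)+\A(\bar x_2)-\A(\bar y)$ and Fredholm index $\mu(\bar x_1)+\mu(\bar x_2)-\mu(\bar y)-d$. The solutions of positive energy are regular for a generic almost complex structure. Those of zero energy satisfy $du=X_{H_t}\otimes dt$, so they are the maps $u=z\circ t$, where $z$ is an orbit of $H$.

At such a map the linearized operator is $v\mapsto(\nabla^Hv)^{0,1}$, where $\nabla^H$ is the flat symplectic connection given by the linearized flow. This operator is injective. In fact, an element $v$ of its kernel decays exponentially, and its energy density is a constant multiple of the exact form $d\big(\om(v,\nabla^Hv)\big)$. So $v$ is parallel, and being small at infinity it vanishes. Hence the solutions of zero energy have index at most zero, and those of index zero are regular. Those of negative index have no effect on the count: they disappear under an arbitrarily small perturbation of the equation, which preserves the solutions of index zero just described and, by compactness, creates no others of index zero with the same asymptotics.

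For $z=x$ the index is $d-\mu(\bar x^2)\ge0$. So it is zero, and $x\circ t$ is regular. By the energy formula, the only pair of terms of $\xi$ which can contribute to $\bar x^2$ is $(\bar x,\bar x)$, and the only solution for this pair is $x\circ t$. The coefficient of $\bar x^2$ in $\xi*\xi$ is therefore $\pm a^2\neq0$.
\end{proof}

\begin{Prop}\label{prop:dich}
Let $\varphi=\varphi_H\ne\one$.
\begin{enumerate}
\item If $\kappa>0$, then $H$ has two orbits with different augmented indices.
\item If $\kappa=0$, then either some $H^{(k)}$ has two orbits with different augmented indices, or $\gamma(\varphi^n)=n\gamma(\varphi)$ for all $n\ge1$.
\end{enumerate}
\end{Prop}

\begin{proof}
Lemma \ref{lem:carrier}, applied to $H$ and to $\overline H$, gives orbits $x,y$ of $H$ with $I_H(x)\ge2\kappa\,c(H)$ and $-I_H(y)\ge2\kappa\,c(\overline H)$. Thus
\[
I_H(x)-I_H(y)\ge2\kappa\gamma(H),
\]
and (1) follows from (S4).

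Let $\kappa=0$, so that $I=\Delta$. Suppose that for each $k$ all orbits of $H^{(k)}$ have the same mean index $a_k$. Iterating an orbit of $H$ shows that $a_k=ka_1$, while $0\le a_k\le2d$ by Lemma \ref{lem:carrier}. So $a_k=0$ for all $k$. Lemma \ref{lem:double} now applies to every iterate of $H$ and of $\overline H$, and gives $\gamma(\varphi^{2^j})=2^j\gamma(\varphi)$. For $2^j\ge n$, subadditivity yields
\[
2^j\gamma(\varphi)\le\gamma(\varphi^n)+(2^j-n)\gamma(\varphi).
\]
Thus $\gamma(\varphi^n)\ge n\gamma(\varphi)$. The opposite inequality follows from (S2).
\end{proof}

\section{Rotation of bi-Lipschitz symplectic maps}

The form $\tau_\psi$ involves second derivatives of $\psi$. In this section we bound the variation of $F$ in a way which depends on them only logarithmically. We write $B$ for the closed unit ball in $(\R^{2d},\om_0)=\C^d$.

\subsection{Loops of balls}

In this subsection $C$ denotes constants depending only on $d$. The first lemma uses the fact that a Floer generator with no trajectories of small energy survives perturbations which are small in Hofer's norm; compare \cite{CGG2}.

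\begin{Lemma}\label{lem:loop}
Let $G_t,P_t$, $t\in[0,T]$, be compactly supported Hamiltonians on $\R^{2d}$ with $\int_0^T\max|G_t-P_t|\,dt\le1/25$. Suppose that $\varphi_G^T$ is the identity on $B$. Then the rotation $\rho$ of the loop $d\varphi_G^t(0)$ satisfies
\[
|\rho|\le C+d\int_0^T\max\|\operatorname{Hess}P_t\|\,dt.
\]
\end{Lemma}

\begin{proof}
Fix a compactly supported function $h$ which equals $-\frac\pi2|z|^2$ on $B$. Its time one map is $z\mapsto-z$ on $B$. Let $K$ be obtained by running first $G$ and then $h$, with time reparametrized so that $K$ is $1$-periodic and vanishes near integer times. Define $K'$ in the same way from $P$. We regard both as Hamiltonians on a large flat torus.

We have $\varphi_K(z)=-z$ on $B$. So the origin gives a non-degenerate orbit $x$, with $|\mu(x)-\rho|\le C$, and all other orbits are disjoint from the tube $\bigcup_t\{t\}\times\varphi_K^t(B)$. We make $K$ non-degenerate by a small perturbation outside this tube, and $K'$ by a $C^2$-small perturbation. Choose a $1$-periodic almost complex structure which equals $(\varphi_K^t)_*i$ on the tube. Every non-constant Floer trajectory has an end outside the tube, so a generic such structure is regular.

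We claim that a non-constant Floer trajectory $u$ with one end at $x$ has energy at least $\pi/32$. Put $v(s,t)=(\varphi_K^t)^{-1}u(s,t)$. On $v^{-1}(B)$ this map is $i$-holomorphic and satisfies $v(s,t+1)=-v(s,t)$, so there it descends to $\R\times\R/2\Z$. At one end $v$ tends to $0$, and at the other to a point outside $B$. Hence $v$ passes through a point $q$ with $|q|=1/2$, and it is proper over the ball of radius $1/4$ about $q$. By the monotonicity lemma its area in that ball is at least $\pi/16$. This area is at most twice the energy of $u$, which proves the claim.

Let $\Phi$ and $\Psi$ be the continuation maps from $K$ to $K'$ and back. Then $\Psi\Phi-\mathrm{id}=\p Q+Q\p$, where $Q$ raises action by at most $2/25$ plus an arbitrarily small error, hence by less than $\pi/32$. By the claim, $x$ occurs neither in $\p Qx$ nor in $Q\p x$. Therefore $\Phi x\ne0$, and $K'$ has an orbit of index $\mu(x)$. We conclude by applying \eqref{eqn:hess} and \eqref{eqn:indices} to that orbit.
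\end{proof}

A smooth path of symplectic embeddings $e_t\colon B\to\R^{2d}$ is generated by functions $G_t$ on $e_t(B)$, unique up to constants. For $L\ge1$, we call the path {\em $L$-controlled} if
\begin{equation}\label{eqn:control}
|G_t(w)-G_t(w')|\le L|w-w'|+L^2|w-w'|^2\qquad\text{for all }t\text{ and all }w,w'\in e_t(B).
\end{equation}

\begin{Lemma}\label{lem:control}
Let $e_t$, $t\in[0,T]$, $T\ge1$, be an $L$-controlled loop based at the inclusion. Then the rotation of $de_t(0)$ is at most $CL^2T^2$ in absolute value.
\end{Lemma}

\begin{proof}
We use Whitney's extension theorem in the following form. Let $f$ be a bounded function on a closed set $E\subset\R^{2d}$ with $|f(w)-f(w')|\le N|w-w'|^2$. Then $f$ has a $C^1$ extension whose differential vanishes on $E$ and is $CN$-Lipschitz. This is \cite[Chapter VI, Theorem 4]{St}, where a rescaling removes the dependence on $\sup|f|$.

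Let $0<\varepsilon\le1$ and fix $t$. Let $E$ be a maximal $\varepsilon/L$-separated subset of $e_t(B)$. By \eqref{eqn:control}, $G_t|_E$ satisfies the hypothesis with $N=2L^2/\varepsilon$. It still does if we add to $E$ the exterior of a sufficiently large ball, with value zero there. Let $P$ be the extension. Every point of $e_t(B)$ is within $\varepsilon/L$ of a point of $E$, so $|G_t-P|\le C\varepsilon$ on $e_t(B)$. After increasing $C$, this estimate survives mollification of $P$ and small changes of $t$.

A partition of unity in $t$ now gives a smooth compactly supported Hamiltonian $P_t$ with
\[
\|\operatorname{Hess}P_t\|\le CL^2/\varepsilon\ \text{ on }\R^{2d},\qquad|G_t-P_t|\le C\varepsilon\ \text{ on }e_t(B).
\]
Extend $G_t-P_t$ to a smooth compactly supported function bounded by $2C\varepsilon$. This extends $G_t$ to a Hamiltonian on $\R^{2d}$ whose flow on $B$ is $e_t$. If $\varepsilon$ is a small constant times $1/T$, then Lemma \ref{lem:loop} applies and gives the bound $C+CTL^2/\varepsilon\le CL^2T^2$.
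\end{proof}

\subsection{Variation of the function $F$}

\begin{Prop}\label{prop:john}
Suppose that $\kappa>0$ and that $\theta$ is bounded. There is a constant $C$ with the following property. For a symplectic isotopy from $\one$ to $\psi$, put $L=\Gamma_1(\psi)$ and $\Lambda=2+L+\max|\nabla d\psi|$. Then
\[
|F(\tilde x)-F(\tilde y)|\le C\,L^3(\log\Lambda)^2\,\big(1+\dist(\tilde x,\tilde y)\big)\qquad\text{for all }\tilde x,\tilde y\in\wt M.
\]
\end{Prop}

\begin{proof}
All constants below are independent of $\psi$. Cover $M$ by finitely many Darboux balls, each of which extends to a larger one. Replace $L$ by $CL$ and $\Lambda$ by $C\Lambda^2$. We may then assume that, in these charts, $L$ bounds the first derivatives of $\psi^{\pm1}$ and $\Lambda\ge L$ bounds the second derivatives of $\psi$.

Let $c_0\le1/2$ be a small constant, and put $r_1=c_0/L$ and $r_0=r_1/\Lambda$. By subdividing a geodesic, it suffices to show that
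\begin{equation}\label{eqn:local}
|F(\tilde x)-F(\tilde y)|\le CL^2(\log\Lambda)^2\qquad\text{if }\dist(\tilde x,\tilde y)\le c_0^2/L.
\end{equation}
Let $x,y\in M$ be the projections of two such points. For small $c_0$ there are a source chart and a target chart containing the Euclidean balls of radius $5c_0$ about $x$ and $\psi(x)$ respectively, and $|x-y|\le r_1$ in the source chart. We write $\psi$ in these charts. Let $\rho$ be the rotation of the path of matrices $d\psi(p)$, as $p$ runs along the segment $[x,y]$.

The segment and its image have bounded length. So the integral of $\wt\psi_1^*\theta-\theta$ along the lifted segment is bounded. For the same reason, and by \eqref{eqn:defect}, passing from the coordinate frames to fixed unitary frames over the charts shows that $|\int_{[x,y]}\tau_\psi-\rho|\le C$. By Lemma \ref{lem:F}(1), it remains to prove $|\rho|\le CL^2(\log\Lambda)^2$.

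\smallskip
{\em Step 1. A loop of balls.}
For $p\in[x,y]$ and $0<r\le r_1$ put
\[
e_{p,r}(z)=\frac{\psi(p+rz)-\psi(p)}r.
\]
These are symplectic embeddings of $B$ with $de_{p,r}(0)=d\psi(p)$. The family extends smoothly to $r=0$ by $e_{p,0}=d\psi(p)$. Consider the following loop.
\begin{itemize}
\item[(a)] Go from the inclusion to $d\psi(x)$ through linear maps. Use the polar decomposition $d\psi(x)=Ue^S$. First reach $e^S$ along its one-parameter subgroup in time $1+\log L$, and then apply a shortest unitary path to $U$ in time $1$.
\item[(b)] With $p=x$, increase $r$ linearly from $0$ to $r_0$ in time $1$.
\item[(c)] Increase $r$ from $r_0$ to $r_1$ with $\dot r=r$. Move $p$ from $x$ to $y$ in time $1$. Then decrease $r$ to $r_0$ with $\dot r=-r$.
\item[(d)] Return to the inclusion by the reverses of (b) and (a), with $y$ in place of $x$.
\end{itemize}
The total time is at most $C\log\Lambda$. Since $\delta(e^{tS})=1$, each linear part has rotation at most $d$ in absolute value. So the rotation of the differentials at the origin along the loop differs from $\rho$ by at most $2d$. We will show that each part is $CL$-controlled. Slowing down near the corners then gives a smooth $CL$-controlled loop, and Lemma \ref{lem:control} proves \eqref{eqn:local}.

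Below, $e$ is an embedding in the loop, $V$ is the velocity field on its image, and $dG=-\iota_V\om_0$ on $e(B)$. We take $z,z'\in B$, and write $w=e(z)$, $w'=e(z')$ and $s=|w-w'|$.

\smallskip
{\em Step 2. Parts (a), (b) and (d).}
In (a) the set $e(B)$ is convex and $|V|\le\pi L$, so $|G(w)-G(w')|\le\pi Ls$. In (b) both $|V|$ and $\|de-d\psi(x)\|$ are at most $\Lambda r_0\le1/(2L)$. The second bound gives $|z-z'|\le2Ls$. Integrating $dG$ along $e([z,z'])$, we obtain $|G(w)-G(w')|\le Ls$. Part (d) is the same.

\smallskip
{\em Step 3. Part (c).}
Here $|\dot p|\le r$ and $|\dot r|\le r$. The formula for $e$ makes sense at every $\zeta$ for which $p+r\zeta$ and its image lie in the two charts. On the image of this larger domain,
\[
V=e_*Y-Y',\qquad Y(\zeta)=\frac{\dot p+\dot r\zeta}r,\qquad Y'(\zeta)=\frac{d\psi(p)\dot p+\dot r\zeta}r.
\]
Consequently
\begin{equation}\label{eqn:V}
|V(e(\zeta))|\le L(2+|\zeta|)+|e(\zeta)|.
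\end{equation}
The curve $e([z,z'])$ has length at most $2L$, and $|V|\le4L$ along it. Hence $|G(w)-G(w')|\le8L^2$, which is enough if $s\ge1$.

Let $s\le1$. The preimage of the chord $[w,w']$ has length at most $Ls$. Before rescaling it therefore stays within $3c_0$ of $x$, so it lies in the domain of $e$. By \eqref{eqn:V},
\begin{equation}\label{eqn:chord}
\Big|\int_{[w,w']}\iota_V\om_0\Big|\le4Ls+L^2s^2.
\end{equation}
We must check that this integral computes $G(w)-G(w')$. Let $\beta$ be the closed curve formed by $e([z,z'])$ and the chord. Both $\iota_Y\om_0$ and $\iota_{Y'}\om_0$ have differential $2(\dot r/r)\om_0$. Thus
\[
\int_\beta\iota_V\om_0=2\,\frac{\dot r}r\,(a_1-a_2),
\]
where $a_1$ and $a_2$ are the symplectic areas enclosed in $\R^{2d}$ by $e^{-1}(\beta)$ and $\beta$. Both curves have length at most $3L$, so $|a_1-a_2|\le CL^2$.

Before rescaling, these curves bound discs $D_1$ and $D_2$ in the source and target charts, of areas $r^2a_1$ and $r^2a_2$. The discs $\psi(D_1)$ and $D_2$ have the same boundary in $M$. Hence
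\[
r^2(a_1-a_2)\in\om(\pi_2(M))\subset\kappa^{-1}\Z.
\]
This number is at most $Cc_0^2$ in absolute value, with $C$ independent of $c_0$. It therefore vanishes if $c_0$ was chosen small enough. So \eqref{eqn:chord} bounds $|G(w)-G(w')|$, and part (c) is $4L$-controlled.
\end{proof}

\section{Proof of Main Theorem}

Part (1) is the case of bounded $u_\sigma$ in the following statement.

\begin{Thm}\label{thm:general}
Let $\kappa\ge0$, and suppose that a closed form $\sigma$ representing $c_1+\kappa[\om]$ vanishes on $\pi_2(M)$. For every element $\varphi\ne\one$ of a finitely generated subgroup of $\Ham(M,\om)$, there is a constant $C$ such that
\[
n\lesssim\|\varphi^n\|\cdot\big(1+u_\sigma(C\|\varphi^n\|)\big).
\]
\end{Thm}

\begin{proof}
We may take $\sigma$ as in Section \ref{sec:aug}. Fix a finite symmetric generating set and a Hamiltonian for each generator. Let $\varphi=\varphi_H$, and apply Proposition \ref{prop:dich}.

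Suppose first that $\kappa=0$ and $\gamma(\varphi^n)=n\gamma(\varphi)$ for all $n$. By (S2) and (S5) we have $\gamma(\varphi^n)\le C\|\varphi^n\|$. Since $\gamma(\varphi)>0$, the theorem follows.

Otherwise some $H^{(k)}$ has two orbits $x,y$ with different augmented indices. Since $\|\varphi^{kn}\|\le k\|\varphi^n\|$, we may replace $\varphi$ by $\varphi^k$ and assume that
\[
\alpha:=I_H(x)-I_H(y)>0.
\]
Fix lifts $\tilde x,\tilde y$ of $x(0),y(0)$. By Lemma \ref{lem:F}(2), for every primitive $\theta$,
\begin{equation}\label{eqn:lower}
F_n(\tilde x)-F_n(\tilde y)\ge\alpha n-d.
\end{equation}

Let $\ell=\|\varphi^n\|$. Concatenating the isotopies of $\ell$ generators gives a second Hamiltonian isotopy from $\one$ to $\varphi^n$. Let $F$ be its function \eqref{eqn:F}. The two isotopies give the same lift of $\varphi^n$, so $F-F_n$ is constant by Lemma \ref{lem:F}(1).

We estimate the three terms of $F$ at $\tilde x$ and $\tilde y$. By \eqref{eqn:defect}, each generator changes $R$ by a bounded amount, so $|R|\le C\ell$. The second term is also at most $C\ell$ in absolute value. The trajectories of $\tilde x$ and $\tilde y$ have length at most $C\ell$, and for $\ell\ge1$ they lie in $B(C\ell)$. Choose $\theta$ with $|\theta|\le1+u_\sigma(C\ell)$ on this ball. Then \eqref{eqn:lower} gives
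\[
\alpha n-d\le C\ell\big(1+u_\sigma(C\ell)\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of part (2)]
Let $\kappa>0$ and fix a bounded primitive $\theta$. Choose a symplectic isotopy from $\one$ to $\varphi$, which we take to be Hamiltonian if $\varphi$ is. Let $F_n$ be the function \eqref{eqn:F} of its $n$-fold iterate. The chain rule gives
\[
\nabla d\varphi^n=\sum_{k=0}^{n-1}d\varphi^{n-k-1}\circ(\nabla d\varphi)(d\varphi^k\,\cdot\,,d\varphi^k\,\cdot\,),
\]
so $|\nabla d\varphi^n|\le Cn\overline\Gamma_n^{\,3}$. By Proposition \ref{prop:john},
\begin{equation}\label{eqn:upper}
|F_n(\tilde x)-F_n(\tilde y)|\le CE_n\big(1+\dist(\tilde x,\tilde y)\big),\qquad E_n:=\Gamma_n^3\,\log^2(2n\overline\Gamma_n).
\end{equation}
We claim that $n\lesssim E_n$. If $\varphi$ is Hamiltonian, this follows from Proposition \ref{prop:dich}(1), \eqref{eqn:lower} and \eqref{eqn:upper}.

If $\varphi$ is not Hamiltonian we use its flux, as Bae does in \cite{Bae}. The class $\int_0^1[\iota_{X_t}\om]\,dt\in H^1(M,\R)$ is non-zero \cite{MS}. So there is a deck transformation $a$ for which the constants $H_t\circ a-H_t$ have a non-zero integral $\nu$ over $[0,1]$. We compare the terms of $F_n$ at $a^k\tilde x$ and at $\tilde x$. The first terms agree. The second terms differ by $2\kappa kn\nu$, because $a$ commutes with the lifted isotopy. The third terms are bounded by $Cn$, uniformly in $k$. Since $\dist(\tilde x,a^k\tilde x)\le Ck$, the estimate \eqref{eqn:upper} gives
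\[
2\kappa kn|\nu|-Cn\le CE_n(1+k).
\]
Dividing by $k$ and letting $k\to\infty$ proves the claim.

If $\overline\Gamma_n\le n$, the claim gives $n\le C\overline\Gamma_n^{\,3}\log^2(2n)$, which is the required bound. If $\overline\Gamma_n>n$, the bound holds trivially.
\end{proof}

\begin{proof}[Proof of the Corollary]
We follow \cite[1.6.J]{Pol}. By Margulis' theorem \cite{Ma}, a normal subgroup of $G$ is finite or has finite index. In particular the commutator subgroup $G'$ has finite index. It is mapped into $\Ham(M,\om)$, because $\Symp_0(M,\om)/\Ham(M,\om)$ is abelian. The group $G'$ is again an irreducible non-uniform lattice. It is finitely generated, and by \cite{LMR} it contains an element $g$ of infinite order with $\|g^n\|\lesssim\log n$. By part (1) of Main Theorem, $g$ is mapped to $\one$. So the kernel is an infinite normal subgroup of $G$, and has finite index.
\end{proof}

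\begin{Rmk}
By Theorem \ref{thm:general}, the Corollary remains true whenever $c_1+\kappa[\om]$ vanishes on $\pi_2(M)$ for some $\kappa\ge0$ and its cofilling function grows at most polynomially.
\end{Rmk}

\end{document}
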